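\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{keyexample}[theorem]{Key Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ov}{\overline}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Bun}{\mathrm{Bun}}
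\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\Fix}{\mathrm{Fix}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spd}{Spd}

\title[Global $\B(G)$ and Igusa varieties]{Global $\B(G)$ and the trace formula for Igusa varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
We prove the trace formula for the cohomology of Igusa varieties conjectured by Bertoloni Meli and Shin, for all Shimura data of abelian type with cuspidal center and all primes at which the group is quasi-split. It was previously known for data of Hodge type at primes of good reduction. The proof compares fixed points with special points of the complex Shimura variety and with Kottwitz's set $\B(\Q,G)$. It uses no form of the Langlands--Rapoport conjecture, and it applies beyond abelian type whenever Igusa varieties exist. The stable trace formula for these Igusa varieties follows.
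\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(G,X)$ be a Shimura datum with Hodge cocharacter $\mu$, let $p$ be a prime, and let $b\in G(\breve{\Q}_p)$ represent a class in $\B(G,\mu^{-1})$, with $\sigma$-centralizer $J$. The Igusa variety $\Ig$ attached to $b$ is a tower of varieties over $\ov{\F}_p$ with an action of
\begin{equation*}
\mc{G}=G(\A_f^p)\times J(\Q_p).
\end{equation*}
Its cohomology links the cohomology of the Shimura variety to that of local Shimura varieties. It is the global input in the work of Harris and Taylor \cite{HT} and in the torsion vanishing theorem of Caraiani and Scholze \cite{CS}.

One computes this cohomology by first expressing traces of Hecke operators as sums of orbital integrals, and then stabilizing the sums. The second step is now understood in great generality. It was carried out in the PEL case by Shin \cite{Shi10}. The transfer factors at non-regular elements that occur in it were made explicit by Bertoloni Meli \cite{BM}, using an adelic form of Kottwitz's global set $\B(F,G)$ \cite{Kot14}. Bertoloni Meli and Shin \cite{BMS} then stabilized the expected formula for every Shimura datum with $G_{\Q_p}$ quasi-split.

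The formula being stabilized, however, is a conjecture \cite[Conjecture 1.2.1]{BMS}. After \cite{HT}, it was proved by Shin \cite{Shi09} for unramified PEL data of types A and C, and by Mack-Crane \cite{MC} for data of Hodge type with hyperspecial level at $p$. The last proof rests on the work of Kisin \cite{Kis} and Kisin--Shin--Zhu \cite{KSZ} towards the conjecture of Langlands and Rapoport \cite{LR}. When $b$ is basic, the Igusa variety has dimension zero and the question is one of $p$-adic uniformization, for which see \cite{ShW}.

Our main result proves the conjecture for abelian type at every quasi-split prime. This includes $p=2$ and primes at which $G$ is wildly ramified. We assume throughout that the center of $G$ is \emph{cuspidal}, meaning that it has the same split rank over $\Q$ and over $\R$. This holds for all data of Hodge type and all adjoint data.

\begin{theorem}[Imprecise version of Theorems \ref{thm:abelian} and \ref{thm:main}]\label{thm:intro}
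Suppose that $(G,X)$ is of abelian type with cuspidal center and that $G_{\Q_p}$ is quasi-split. Let $\xi$ be an algebraic representation of $G$, let $f\in C_c^\infty(\mc{G})$, and let $f^{(n)}$ be the translate of $f$ by the $n$th power of Frobenius. For all large $n$,
\begin{equation*}
\tr\big(f^{(n)}\mid H_c(\Ig,\xi)\big)=\sum_{\beta}\sum_{\epsilon}\frac{\vol\big(G_{\beta,\epsilon}^\circ(\Q)\backslash G_{\beta,\epsilon}^\circ(\A_f)\big)}{[G_{\beta,\epsilon}(\Q):G^\circ_{\beta,\epsilon}(\Q)]}\,O_\epsilon(f^{(n)})\tr\xi(\epsilon).
\end{equation*}
Here $\beta$ runs over an explicit subset of $\B(\Q,G)$, and $\epsilon$ runs over the rational conjugacy classes of the automorphism group $G_\beta$. The right side equals the sum over Kottwitz parameters conjectured in \cite{BMS}.
\end{theorem}

The stable trace formula of \cite{BMS} therefore holds for these Igusa varieties (Corollary \ref{cor:stable}). The hypothesis of abelian type is used only to know that Igusa varieties exist. The count itself needs the three properties listed in Definition \ref{def:igusa}, none of which mentions abelian varieties or integral models.

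The earlier proofs begin by classifying the points of $\Ig$. We do not do this. Instead we build from $\B(\Q,G)$ a $\mc{G}$-set $\mc{M}$, and prove that $\mc{M}$ and $\Ig(\ov{\F}_p)$ have the same numbers of fixed points. There are two steps.

Suppose first that $\gamma\in\mc{G}$ is strongly regular at $p$. The Igusa variety is a fiber of the Hodge--Tate period map, and we can choose this fiber so that $\gamma$ acts on it through a Hecke operator in $G(\A_f)$. The fixed points of $\gamma$ then become special points of the complex Shimura variety, and we can list them using the complex uniformization. Twisting by a class in $\B(\Q,T)$, where $T$ is the centralizer, matches them exactly with the fixed points of $\gamma$ on $\mc{M}$. The vanishing of the Kottwitz invariant and the existence of points with given invariants both come out of this bijection.

For non-regular $\gamma$ the complex fixed points are no longer isolated, and we argue by induction on the centralizer. The two fixed point sets give finite-dimensional modules over a Hecke algebra of the centralizer at an auxiliary prime. By induction their characters differ by a multiple of $\phi\mapsto\phi(1)$. This functional does not factor through a finite-dimensional quotient algebra, so the multiple is zero.

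Several ingredients come from elsewhere. The description of the fibers of the period map is due to Caraiani and Scholze \cite{CS}, and we use it in the form of the Igusa stacks of \cite{Zha,DHKZ1,Kim1,DHKZ2}. Lifting a point along a maximal torus of automorphisms is the method of Zink \cite{Zin} and Kisin \cite{Kis}, and the local result that makes it possible here is due to Kisin, Madapusi Pera and Shin \cite{KMS}. Fixed points of regular elements on the flag variety play a similar role in the local work \cite{HKW}. The set $\mc{M}$ is a form of the Langlands--Rapoport set; for the use of Kottwitz's gerb in this context, see \cite[\S9]{Sch18}, \cite{ST} and, over function fields, \cite{HK}. The last step of the induction is a simple case of Langlands' separation of discrete and continuous measures.

We do not prove that $\Ig(\ov{\F}_p)$ and $\mc{M}$ are isomorphic. Nor do we treat non-cuspidal centers, which are allowed in \cite{BMS}, or construct Igusa varieties beyond abelian type.

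The paper is arranged as follows. In \S\ref{s:BG} we construct $\mc{M}$ and relate it to special points. In \S\ref{s:igusa} we state the properties of Igusa varieties that we use and verify them for abelian type. In \S\ref{s:count} we compare fixed points and derive the trace formula.

\section{Global \texorpdfstring{$\B(G)$}{B(G)} and Admissible Classes}\label{s:BG}

\begin{setup}\label{setup}
The following objects are fixed for the rest of the paper:
\begin{itemize}
\item a Shimura datum $(G,X)$ whose center $Z_G$ is cuspidal;
\item a prime $p$ such that $G_{\Q_p}$ is quasi-split;
\item an isomorphism of $\C$ with the completion $C$ of $\ov{\Q}_p$;
\item an element $b\in G(\breve{\Q}_p)$ with class in $\B(G,\mu^{-1})$, with Newton cocharacter $\nu_b$ and $\sigma$-centralizer $J$.
\end{itemize}
Here $\{\mu\}$ is the conjugacy class of the cocharacters $\mu_h$ for $h\in X$. The field $\ov{\Q}\subset\C\cong C$ has distinguished places $v_\infty$ and $v_p$, and we also choose a place above every other prime. We write $\Gamma=\Gal(\ov{\Q}/\Q)$ and $\Gamma_v$ for the decomposition groups. Over an algebraic closure of $\breve{\Q}_p$ we identify $J$ with the centralizer of $\nu_b$ in $G$. We put $k=\ov{\F}_p$ and $\mc{G}=G(\A_f^p)\times J(\Q_p)$.
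\end{setup}

\subsection{Review of \texorpdfstring{$\B(F,G)$}{B(F,G)}}
Let $F$ be $\Q$ or one of its completions, and let $H$ be a linear algebraic group over $F$. A \emph{cocycle} in $H$ means an algebraic $1$-cocycle $\beta=(\nu,x)$ of Kottwitz's gerb, as in \cite{Kot14} and \cite[\S2]{BM}. Thus $\nu$ is a homomorphism from the band of the gerb to $H_{\ov{F}}$, and $x$ is a cocycle extending $\nu$. Each cocycle is defined at the level of some finite Galois extension, which we enlarge freely. An element $g\in H(\ov{F})$ is an isomorphism from $(\nu,x)$ to $(g\nu g^{-1},\,w\mapsto gx_ww(g)^{-1})$, and $\B(F,H)$ is the set of isomorphism classes. The automorphism group $H_\beta$ is the $F$-form of the centralizer of $\nu$ defined by the operators $\Int(x_w)\circ w$. A cocycle is \emph{basic} if $\nu$ is central.

For a finitely generated $\Gamma$-module $\Lambda$, put $A(\Lambda)=(\Lambda\otimes\Z[V_K]_0)_{\Gal(K/\Q)}$. Here $K$ is a large Galois number field and $\Z[V_K]_0$ is the group of formal sums of its places with coefficients adding up to zero. The functor $A$ is right exact, and there is an exact sequence
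\begin{equation}\label{eq:A}
A(\Lambda)\to\bigoplus_v\Lambda_{\Gamma_v}\xrightarrow{\Sigma}\Lambda_\Gamma\to0.
\end{equation}
We use the following results of Kottwitz \cite[\S\S10--15]{Kot14}. In (B2)--(B4) the group $H$ is connected reductive.
\begin{enumerate}
\item[(B1)] The classes with trivial $\nu$ form $H^1(F,H)$. A cocycle $\beta$ over $\Q$ has localizations $\beta_v$. The image of $\nu$ is generated by the images of its local components at the places of $\ov{\Q}$, and the operators $\Int(x_w)\circ w$ permute these components as $\Gamma$ permutes the places.
\item[(B2)] There are maps $\kappa_H:\B(\Q,H)\to A(\pi_1(H))$ and $\kappa_H:\B(\Q_v,H)\to\pi_1(H)_{\Gamma_v}$, functorial in $H$ and compatible with localization. They are bijective for tori, and bijective on basic classes when $v$ is finite. Almost all localizations of a global class are trivial.
\item[(B3)] The map $\beta\mapsto(\kappa_H(\beta),\beta_\infty)$ is a bijection from the basic classes in $\B(\Q,H)$ to the pairs consisting of an element of $A(\pi_1(H))$ and a basic class in $\B(\R,H)$ with the same image in $\pi_1(H)_{\Gamma_\infty}$ \cite[Proposition 15.1]{Kot14}.
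\item[(B4)] The groupoid of cocycles over $\Q_p$ is equivalent, functorially in $H$, to that of elements of $H(\breve{\Q}_p)$ under $\sigma$-conjugation \cite[Appendix B]{Kot97}.
\end{enumerate}

\subsection{Twisting}
Let $\beta=(\nu,x)$ be a cocycle in $G$ and $t=(\nu',y)$ a cocycle in $G_\beta$. Then $t\beta=(\nu'\nu,\,w\mapsto y_wx_w)$ is a cocycle in $G$. This operation commutes with localization.

\begin{lemma}\label{lem:twist}
\leavevmode
\begin{enumerate}
\item Let $S$ be a finite tuple in $G_\beta(F)$ whose centralizer in $G_{\ov{F}}$ centralizes $\nu$, and let $H\subset G_\beta$ be this centralizer. Then $t\mapsto(t\beta,S)$ is a bijection from $\B(F,H)$ to the isomorphism classes of pairs $(\beta',S')$ in which $S'$ is a tuple in $G_{\beta'}(F)$ that is $G(\ov{F})$-conjugate to $S$.
\item If $t$ is a cocycle in a maximal torus $T\subset G_\beta$, then $\kappa_G(t\beta)-\kappa_G(\beta)$ is the image of $\kappa_T(t)$ under the map induced by $X_*(T)\to\pi_1(G)$.
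\end{enumerate}
\end{lemma}
\begin{proof}
For (1), every pair is isomorphic to one with $S'=S$. For $\beta'=(\nu'',x')$, the tuple $S$ lies in $G_{\beta'}(F)$ exactly when $x'_wx_w^{-1}$ centralizes $S$ for all $w$. In that case $(\nu''\nu^{-1},\,x'x^{-1})$ is a cocycle in $H$, since $\nu$ is central in $H$. Isomorphisms between such pairs are given by elements of $H(\ov{F})$.

If $G_{\mathrm{der}}$ is simply connected, both sides of (2) are computed in the torus $G/G_{\mathrm{der}}$, where the assertion is clear. In general, choose a $z$-extension $\tilde{G}\to G$. By \cite[Proposition 2.8]{Kot14} we can lift $\beta$ to a cocycle $\tilde\beta$ in $\tilde{G}$, and lift $t$ to the preimage of $T$ in $\tilde{G}_{\tilde\beta}$. Now apply the functoriality of $\kappa$.
\end{proof}

\subsection{The real place}
Let $h\in X$ factor through a maximal torus $T\subset G_\R$. The real gerb is the Weil group $\C^\times\cup\C^\times\mathbf{j}$. Let $b_h$ be the cocycle in $T$ with $\nu=\mu_h\ov{\mu}_h$ and $x_{\mathbf{j}}=\mu_h(-1)$. We have $\kappa_T(b_h)=\mu_h$. Indeed, by functoriality it suffices to check this for $\mathrm{Res}_{\C/\R}\mathbb{G}_m$, where a class is determined by $\nu$.

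The class $b_X\in\B(\R,G)$ of $b_h$ is basic and independent of $h$. The group $G_{b_h}$ is the twist of $G_\R$ by $\Int(h(i))$, so it is anisotropic modulo its center.

\begin{lemma}\label{lem:real}
\leavevmode
\begin{enumerate}
\item Let $T_1\subset G_{b_h}$ be a maximal torus and let $\lambda_1\in X_*(T_1)$ lie in $\{\mu\}$. Then $(T_1,\lambda_1)$ is $G_{b_h}(\R)$-conjugate to $(T,\mu_h)$.
\item If $I\subset G_\R$ is connected reductive and contains $T$, then $b_h$ gives the only class in $\B(\R,I)$ with image $b_X$.
\end{enumerate}
\end{lemma}
\begin{proof}
In a real group that is anisotropic modulo its center, all maximal tori are conjugate over $\R$, and every element of the Weyl group has a real representative. This gives (1).

A class as in (2) has the same central $\nu$ as $b_h$, so it is $tb_h$ with $t$ in the kernel of $H^1(\R,I_{b_h})\to H^1(\R,G_{b_h})$. We may take $t$ valued in $T$ by \cite[Lemma 10.2]{Kot86}. Write $t_\tau=g^{-1}\tau(g)$ with $g\in G_{b_h}(\C)$. Then $\Int(g)|_T$ is defined over $\R$, so $g\in G_{b_h}(\R)T(\C)$ by the facts just recalled. Hence $t$ is a coboundary in $T$.
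\end{proof}

\subsection{The place \texorpdfstring{$p$}{p}}

\begin{definition}
A \emph{lifting datum} $(T,\lambda,j)$ consists of a maximal torus $T\subset G_{\Q_p}$, a cocharacter $\lambda\in X_*(T)$ in $\{\mu\}$, and an embedding $j=\Int(g):T\to J$. We require that $g\in G(\breve{\Q}_p)$ satisfies $gb_\lambda\sigma(g)^{-1}=b$ for some $b_\lambda\in T(\breve{\Q}_p)$ with $\kappa_T(b_\lambda)=-\lambda$.
\end{definition}

The next lemma is the only point in the proof of Theorem \ref{thm:main} where we use that $G_{\Q_p}$ is quasi-split.

\begin{lemma}\label{lem:lift}
Every maximal torus $T'\subset J$ equals $j(T)$ for some lifting datum $(T,\lambda,j)$.
\end{lemma}
\begin{proof}
The group $G_{\Q_p}$ is quasi-split, $\mu$ is minuscule and $b$ lies in $\B(G,\mu^{-1})$. By \cite[Corollary 1.1.17]{KMS}, there is then a cocharacter $\lambda\in X_*(T')$ in $\{\mu\}$ whose Galois average is $-\nu_b$.

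Choose $t\in T'(\breve{\Q}_p)$ with $\kappa_{T'}(t)=\lambda$. The element $tb\in G(\breve{\Q}_p)$ has trivial Newton cocharacter, and $\kappa_G(tb)=0$ by Lemma \ref{lem:twist}(2). So $tb=g\sigma(g)^{-1}$ for some $g\in G(\breve{\Q}_p)$. The torus $T=g^{-1}T'g$ and the isomorphism $j=\Int(g):T\to T'$ are defined over $\Q_p$. The element $b_\lambda=g^{-1}b\sigma(g)=j^{-1}(t^{-1})$ has the required invariant.
\end{proof}

\subsection{Admissible classes}

\begin{definition}\label{def:adm}
A class $\beta\in\B(\Q,G)$ is \emph{admissible} if
\begin{equation*}
\kappa_G(\beta)=\mu\otimes(v_\infty-v_p),\qquad\beta_\infty=b_X,\qquad\beta_p=[b],
\end{equation*}
and $\beta_v$ is trivial for all other $v$.
\end{definition}

The first condition does not follow from the others when $G$ fails the Hasse principle. It is the reason we need no hypothesis of that kind.

\begin{lemma}\label{lem:embed}
Let $\beta$ be an admissible cocycle. One can choose an isomorphism $\beta_p\cong b$ and trivializations of $\beta_v$ for $v\neq p,\infty$ which together induce a closed embedding $i_\beta:G_\beta(\A_f)\to\mc{G}$.
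\end{lemma}
\begin{proof}
We must show that the trivializations can be taken integral at almost all places. This is the argument used for total localization in \cite[\S14]{Kot14} and \cite[\S2.7]{BM}.

The cocycle factors through an extension of some $\Gal(K/\Q)$ by $D(K)$, where $D$ is the torus with character group $\Z[\Sigma_K]_0$ for a finite set $\Sigma$ of places of $\Q$. For large $\Sigma$, the groups $H^1(\Gal(K_w/\Q_v),D(K_w))$ vanish for all $w\mid v$ \cite[Lemma 14.4]{Kot14}. For $v\notin\Sigma$, the cocycle $\beta_v$ is obtained from a splitting of the localized extension. By the vanishing, any two splittings are conjugate under $D(K_w)$. Since $\nu(D)$ centralizes $G_\beta$, we may use whichever splitting we like.

Fix a set-theoretic section of the extension. Its $2$-cocycle and the values of $\beta$ on it are finitely many elements, so they are integral at almost all $w$. At almost all $w$ we also have $H^2(\Gal(K_w/\Q_v),D(\mc{O}_w))=0$, so there is an integral splitting. Then $\beta_v$ takes values in $G(\mc{O}_w)$. By Lang's theorem and Hensel's lemma it is trivialized by an element of $G(\mc{O}_w)$.
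\end{proof}

We fix a representative of each admissible class together with such an embedding, and define the right $\mc{G}$-set
\begin{equation}\label{eq:M}
\mc{M}=\coprod_{\beta\text{ admissible}}i_\beta(G_\beta(\Q))\backslash\mc{G}.
\end{equation}
Since $G_{\beta,\R}\subset G_{b_X}$ and $Z_G$ is cuspidal, $G_\beta(\R)$ is compact modulo a central $\Q$-split torus. So the elements of $G_\beta(\Q)$ are semisimple, and $G_\beta(\Q)$ is discrete in $\mc{G}$. In particular, a compact open subgroup of $\mc{G}$ acts freely on $\mc{M}$ if its projection to $J(\Q_p)$ is torsion-free.

For a $\Q$-torus $T$ and $\lambda\in X_*(T)$, let $\theta_\lambda$ be a cocycle in $T$ with
\begin{equation*}
\kappa_T(\theta_\lambda)=\lambda\otimes(v_\infty-v_p).
\end{equation*}
Its localizations have invariant $\lambda$ at $\infty$ and $-\lambda$ at $p$, and are trivial elsewhere.

\begin{keyexample}\label{ex:special}
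Let $h\in X$ factor through a maximal $\Q$-torus $T_0\subset G$. Viewed in $G$, the cocycle $\theta_{\mu_h}$ satisfies every condition of Definition \ref{def:adm} except perhaps $\beta_p=[b]$.
\end{keyexample}

All admissible classes arise in this way, and the torus may be prescribed.

\begin{proposition}\label{prop:untwist}
Let $\beta$ be admissible and let $T_1\subset G_\beta$ be a maximal $\Q$-torus. There exists $\lambda_1\in X_*(T_1)$ in $\{\mu\}$ such that $\theta_{\lambda_1}^{-1}\beta$ is trivial at $p$. For every such $\lambda_1$, the cocycle $\theta_{\lambda_1}^{-1}\beta$ is trivial. A trivialization of it carries $(\beta,T_1,\lambda_1)$ to a triple $(\theta_{\mu_h},T_0,\mu_h)$ as in Key Example \ref{ex:special}.
\end{proposition}
\begin{proof}
The existence of $\lambda_1$ follows from Lemma \ref{lem:lift}, applied to the image of $T_1$ in $J$. Put $\beta'=\theta_{\lambda_1}^{-1}\beta$. It is trivial at every finite place. By Lemma \ref{lem:real}(1), the triple $(\beta_\infty,T_1,\lambda_1)$ is isomorphic over $\R$ to one of the form $(b_h,T,\mu_h)$. Hence
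\begin{equation}\label{eq:realtriple}
(\beta'_\infty,T_1,\lambda_1)\cong(1,T,\mu_h).
\end{equation}
So $\beta'$ is everywhere locally trivial, and in particular basic by (B1). Lemma \ref{lem:twist}(2) gives $\kappa_G(\beta')=0$, so $\beta'$ is trivial by (B3).

A trivialization carries $T_1$ isomorphically onto a $\Q$-torus $T_0\subset G$. It differs from the isomorphism \eqref{eq:realtriple} by an element of $G(\R)$. It therefore carries $\lambda_1$ to the Hodge cocharacter of a point of $X$ that factors through $T_0$.
\end{proof}

\section{Igusa Varieties}\label{s:igusa}

\subsection{The properties we use}
Because $Z_G$ is cuspidal, the set of $C$-points of the Shimura variety at infinite level is
\begin{equation*}
\Sh(C)=\Sh(\C)=G(\Q)\backslash\big(X\times G(\A_f)\big).
\end{equation*}
The Hodge--Tate period map $\pi_\HT:\Sh(C)\to\Gr_{G,\mu^{-1}}(C)$ is defined for every Shimura datum and is functorial in the datum; see \cite[\S\S3--4]{Kim1}. Its target is a flag variety, and $\pi_\HT(xg)=g_p^{-1}\pi_\HT(x)$ for $g\in G(\A_f)$.

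Let $T\subset G_{\Q_p}$ be a maximal torus and let $\lambda\in X_*(T)$ lie in $\{\mu\}$. We write $y_\lambda\in\Gr_{G,\mu^{-1}}(C)$ for the image of the single point of $\Gr_{T,\lambda^{-1}}(C)$. For fixed $T$, distinct $\lambda$ give distinct points. If $h\in X$ factors through a $\Q$-torus, functoriality gives
\begin{equation}\label{eq:HTspecial}
\pi_\HT([h,g])=y_{g_p^{-1}\mu_hg_p}.
\end{equation}
We call such points $[h,g]$ \emph{special}. Let $\mc{O}^\flat$ be the ring of integers of the tilt of $C$. It is a $k$-algebra.

\begin{definition}\label{def:igusa}
An \emph{Igusa variety} for $b$ is a perfect $k$-scheme $\Ig$ with a right action of $\mc{G}$ such that the following hold.
\begin{enumerate}
\item[(I1)] For every sufficiently small compact open subgroup $K\subset\mc{G}$, the scheme $\Ig$ is a pro-\'etale $K$-torsor over the perfection $\Ig_K$ of a quasi-projective $k$-scheme.
\item[(I2)] For some integer $r\neq0$, the central element $z=(r\nu_b)(p)\in J(\Q_p)$ acts on each $\Ig_K$ as the Frobenius endomorphism of a model over $\F_{p^{|r|}}$.
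\item[(I3)] For every lifting datum $(T,\lambda,j)$ there is an injection $\Ig(\mc{O}^\flat)\to\pi_\HT^{-1}(y_\lambda)$ whose image contains all special points of the fiber. It is equivariant for $G(\A_f^p)\times T(\Q_p)$, where $T(\Q_p)$ acts on the source through $j$.
\end{enumerate}
\end{definition}

The sign of $r$ depends on conventions and plays no role below. Fix a prime $\ell\neq p$, an isomorphism $\ov{\Q}_\ell\cong\C$, and an algebraic representation $\xi$ of $G$ over $\ov{\Q}_\ell$. The torsor in (I1) and the representation $g\mapsto\xi(g_\ell)$ define a local system $\mc{L}_\xi$ on $\Ig_K$. We obtain a virtual admissible representation of $\mc{G}$,
\begin{equation*}
H_c(\Ig,\xi)=\sum_i(-1)^i\varinjlim_KH^i_c(\Ig_K,\mc{L}_\xi).
\end{equation*}

\subsection{Existence for abelian type}
We recall three inputs.

First, suppose that $(G,X)$ is of abelian type, and let $\Sh^\circ$ be the locus of potentially good reduction \cite{IM}. It contains the special points, and it is the preimage of the corresponding locus for the adjoint datum. By \cite[Theorem I]{DHKZ2} there is a v-stack $\Igs\to\Bun_G$ with an action of $G(\A_f^p)$ and a $G(\A_f)$-equivariant isomorphism
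\begin{equation}\label{eq:cartesian}
\Sh^{\circ}\cong\Igs\times_{\Bun_G}\Gr_{G,\mu^{-1}}.
\end{equation}
The absolute Frobenius of $\Igs$ is the identity relative to the canonical trivialization of Frobenius on $\Bun_G$. These structures are functorial in the Shimura datum \cite[Theorem B]{Kim1}.

Let $\mc{I}$ be the canonical compactification over $\Spd k$ \cite[\S18]{Sch17} of the fiber of $\Igs$ over the bundle $\mc{E}_b:\Spd k\to\Bun_G$. It is a v-sheaf with an action of $\mc{G}$, and it has the same points of rank one as the fiber.

Second, for a separated perfect $k$-scheme $Y$, let $Y^\diamond$ be the v-sheaf attached to $(R,R^+)\mapsto Y(R^+)$, and let $Y^c$ be its canonical compactification. Call a v-sheaf \emph{algebraic} if it is $Y^c$ with $Y$ the perfection of a quasi-projective scheme. For such $Y$ we have the following.
\begin{enumerate}
\item[(a)] For a perfect scheme $Y'$, every map $Y'^\diamond\to Y^c$ comes from a unique morphism $Y'\to Y$. This follows from the full faithfulness of $(-)^\diamond$ \cite[Proposition 18.3.1]{SW}, applied to a projective closure of $Y$.
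\item[(b)] Finite \'etale covers of $Y^c$ come from finite \'etale covers of $Y$. Indeed, vector bundles on $Y^\diamond$ descend to $Y$ by \cite{Kim2}, hence so do finite \'etale algebras. A finite \'etale cover of $Y^c$ is the canonical compactification of its restriction to $Y^\diamond$.
\end{enumerate}

Third, if $(G,X)$ is of Hodge type, then $\mc{I}$ is the canonical compactification of the usual perfect Igusa variety. The latter is a pro-\'etale torsor over a central leaf, under a compact open subgroup of $\mc{G}$ \cite[\S\S4--8]{DHKZ1}. So in this case $\mc{I}/K$ is algebraic for small $K$.

\begin{theorem}\label{thm:abelian}
If $(G,X)$ is of abelian type, then $\mc{I}=\Ig^c$ for an Igusa variety $\Ig$ in the sense of Definition \ref{def:igusa}.
\end{theorem}
\begin{proof}
We first compare $\mc{I}$ with the sheaf $\mc{I}'$ for the adjoint datum $(G',X')$ and the image $b'$ of $b$. Let $K^p\subset G(\A_f^p)$ be a neat compact open subgroup mapping into a neat $K'^p\subset G'(\A_f^p)$. Let $U\subset J(\Q_p)$ be compact open, let $U'\subset J_{b'}(\Q_p)$ be its image, and put $Z_p=U\cap Z_G(\Q_p)$. We claim that
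\begin{equation}\label{eq:fet}
[\mc{I}/K^pU]\to[\mc{I}'/K'^pU']
\end{equation}
is finite \'etale.

This can be checked on a v-cover of the target. We pull back to $\mc{I}'/K'^p$ and extend scalars to $C$. By \eqref{eq:cartesian}, the map becomes the canonical compactification of a fiber, over a point of the common flag variety, of $\Sh^\circ_{K^pZ_p}\to\Sh'^\circ_{K'^p}$. Choose a compact open $K_p\subset G(\Q_p)$ with $K_p\cap Z_G(\Q_p)=Z_p$, and let $K_p'$ be its image. Then the last map is a base change of the finite \'etale map $\Sh_{K^pK_p}\to\Sh'_{K'^pK'_p}$. This proves the claim.

By weak approximation, $G'(\Q)$ is dense in $G'(\R)\times G'(\Q_p)$, and the image of $G(\Q_p)$ is open. So the $G'(\A_f^p)$-translates of the image of $\Sh$ cover $\Sh'$. Their images in $\Sh'_{K'^p}$ are open and closed, so finitely many suffice. Thus finitely many translates of maps of the form \eqref{eq:fet} are jointly surjective.

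Now consider the property that $[\mc{I}/K]$ has an algebraic finite \'etale cover. By (b) it is independent of $K$. By (b) and the last two paragraphs, it holds for $\mc{I}$ if and only if it holds for $\mc{I}'$. There is a datum of Hodge type with adjoint datum $(G',X')$, and $b'$ lifts to it because $\B(G,\mu^{-1})$ depends only on the adjoint datum \cite[\S6.5]{Kot97}. So $\mc{I}$ has the property.

By (a) and (b), the stack $[\mc{I}/K]$ is therefore presented by a finite \'etale groupoid on the perfection of a quasi-projective scheme. Its stabilizer groups embed in $K$, and the scheme of non-identity stabilizer elements is quasi-compact. For an open normal subgroup $K_1\subset K$, the elements lying in $K_1$ form an open and closed subscheme. These subschemes have empty intersection, so they are empty for small $K_1$. For such $K_1$, the groupoid presenting $[\mc{I}/K_1]$ is a finite \'etale equivalence relation, and its quotient $\Ig_{K_1}$ satisfies $\Ig_{K_1}^c=\mc{I}/K_1$. Put $\Ig=\varprojlim\Ig_{K_1}$. The action of $\mc{G}$ comes from (a), and (I1) holds.

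For (I2), we may replace $b$ by a $\sigma$-conjugate with $b\sigma(b)\cdots\sigma^{r-1}(b)=(r\nu_b)(p)$ for some $r>0$. Then $\mc{E}_b$, and with it $\mc{I}$ and the action of $\mc{G}$, is defined over $\F_{p^r}$. By (a) this gives a descent datum on $\Ig_K$, which is effective by quasi-projectivity. At $\mc{E}_b$, the $r$th power of the trivialization of Frobenius on $\Bun_G$ is the automorphism $b\sigma(b)\cdots\sigma^{r-1}(b)$. Since Frobenius is the identity on $\Igs$ relative to this trivialization, the $p^r$-Frobenius of $\mc{I}$ is the action of $(r\nu_b)(p)^{\pm1}$.

Finally, let $(T,\lambda,j)$ be a lifting datum. The image of $y_\lambda$ in $\Bun_G$ is induced from the $T$-bundle $\mc{E}_{b_\lambda}$, and $T(\Q_p)$ acts on it by the automorphisms of this $T$-bundle. The element $g$ defining $j$ identifies it with $\mc{E}_b$, with $T(\Q_p)$ acting through $j$. Taking the fiber of \eqref{eq:cartesian} over $y_\lambda$ gives $\Ig(\mc{O}^\flat)\cong\Sh^\circ(C)\cap\pi_\HT^{-1}(y_\lambda)$. This is (I3).
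\end{proof}

\section{Counting Fixed Points}\label{s:count}

In this section $(G,X)$ is any datum as in Setup \ref{setup}, and $\Ig$ is an Igusa variety for $b$.

\subsection{Kottwitz parameters}
We recall the terms of the formula, following \cite[\S2]{Kot90} and \cite[\S\S1.6--1.7]{KSZ}. Let $\gamma_0\in G(\Q)$ be semisimple and elliptic over $\R$, and put $I_0=G_{\gamma_0}^\circ$. A \emph{Kottwitz parameter} over $\gamma_0$ is a pair $\mf{c}=(a,b_0)$, where
\begin{equation*}
a=(a_v)\in\bigoplus_{v\neq p,\infty}\ker\big(H^1(\Q_v,I_0)\to H^1(\Q_v,G)\big)
\end{equation*}
and $b_0\in\B(\Q_p,I_0)$ is a basic class with image $[b]$. Trivializing $a$ in $G$ and identifying $b_0$ with $b$ carries $\gamma_0$ to an element $\gamma_{\mf{c}}\in\mc{G}$, well defined up to conjugacy.

Let $N=\ker(\pi_1(I_0)\to\pi_1(G))$, and choose $h\in X$ factoring through a maximal torus of $I_{0,\R}$. Choose $n_v\in N$ lifting $\kappa_{I_0}(a_v)$ for $v\neq p,\infty$, almost all zero, and $n_p\in N$ lifting $\kappa_{I_0}(b_0)+\mu_h$. The \emph{Kottwitz invariant} is
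\begin{equation*}
\alpha(\mf{c})=\sum_{v\neq\infty}n_v\ \in\ N_\Gamma\Big/\sum_v\mathrm{im}\,\ker\big(N_{\Gamma_v}\to\pi_1(I_0)_{\Gamma_v}\big),
\end{equation*}
where the second sum is over all places. The group on the right is the dual of Kottwitz's group $\mf{K}(I_0/\Q)$. When $\alpha(\mf{c})=0$, we write $I_{\mf{c}}$ for the inner form of $I_0$ over $\Q$ whose localizations are given by $a$, $b_0$ and $b_h$. Its existence is recovered in the proof below. We also put
\begin{equation*}
c(\gamma_0)=\frac{\big|\ker\big(\ker^1(\Q,I_0)\to\ker^1(\Q,G)\big)\big|}{|(G_{\gamma_0}/I_0)(\Q)|}.
\end{equation*}

For $f\in C_c^\infty(\mc{G})$ let $f^{(n)}(g)=f(gz^{-n})$. Orbital integrals on $\mc{G}$ are taken modulo the finite adelic points of the connected centralizer, with the same Haar measure that is used in the accompanying volume. We can now state the trace formula.

\begin{theorem}\label{thm:main}
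Let $f\in C_c^\infty(\mc{G})$. For all sufficiently large $n$, the trace of $f^{(n)}$ on $H_c(\Ig,\xi)$ equals
\begin{equation}\label{eq:main1}
\sum_{\beta}\sum_{\epsilon}\frac{\vol\big(G_{\beta,\epsilon}^\circ(\Q)\backslash G_{\beta,\epsilon}^\circ(\A_f)\big)}{[G_{\beta,\epsilon}(\Q):G^\circ_{\beta,\epsilon}(\Q)]}\,O_{i_\beta(\epsilon)}(f^{(n)})\tr\xi(\epsilon),
\end{equation}
where $\beta$ runs over the admissible classes and $\epsilon$ over the conjugacy classes in $G_\beta(\Q)$. It also equals
\begin{equation}\label{eq:main2}
\sum_{\gamma_0}c(\gamma_0)\tr\xi(\gamma_0)\sum_{\mf{c}:\ \alpha(\mf{c})=0}\vol\big(I_{\mf{c}}(\Q)\backslash I_{\mf{c}}(\A_f)\big)\,O_{\gamma_{\mf{c}}}(f^{(n)}),
\end{equation}
where $\gamma_0$ runs over the semisimple stable conjugacy classes in $G(\Q)$ that are elliptic over $\R$, and $\mf{c}$ over the Kottwitz parameters over $\gamma_0$.
\end{theorem}

The proof occupies the next four subsections.

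\subsection{Masses}
Let $L$ be a locally profinite group, and let $Z$ be a right $L$-set on which some compact open subgroup $U$ acts freely. We say that $Z$ has \emph{finite mass} if $Z/U$ is finite. Two such sets $Z$ and $Z'$ have \emph{the same mass} if $|Z/U|=|Z'/U|$ for a subgroup $U$ acting freely on both. Neither notion depends on $U$, since shrinking $U$ multiplies these numbers by the index.

For an element or tuple $S$ in $L$, we write $Z^S$ for its fixed points and $L_S$, $U_S$ for its centralizers. For a compact $U$-bi-invariant set $\Omega\subset L$, put
\begin{equation*}
\Fix(Z,\Omega)=\{(x,\epsilon)\in Z\times\Omega:x\epsilon=x\}/U,
\end{equation*}
where $u$ sends $(x,\epsilon)$ to $(xu,u^{-1}\epsilon u)$.

\begin{lemma}\label{lem:fix}
\leavevmode
\begin{enumerate}
\item The set $\Fix(Z,\Omega)$ is the fixed point set of the Hecke correspondence $\Omega$ on $Z/U$. It is the disjoint union of the sets $Z^\epsilon/U_\epsilon$, where $\epsilon$ runs over the $U$-conjugacy classes in $\Omega$.
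\item If $Z$ has finite mass, then $\Fix(Z,\Omega)$ is finite, and its cardinality is the trace of $\Omega$ on $\C[Z/U]$. In particular, each $L_\epsilon$-set $Z^\epsilon$ has finite mass.
\item Suppose that $\Fix(Z,\Omega)$ is finite and that $\epsilon\in L$ has a fixed point in $Z$. Then every element of $\Omega$ in the closure of the conjugacy class of $\epsilon$ is conjugate to $\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
A point of the correspondence is a $U$-orbit of pairs $(x,gU)$ with $gU\subset\Omega$. It is fixed when $xgU=xU$. By freeness, this means that exactly one $\epsilon\in gU$ fixes $x$. This gives (1). The map $\Fix(Z,\Omega)\to Z/U$ has fibers of size at most $|\Omega/U|$, which gives (2).

In (3), every conjugate of $\epsilon$ has a fixed point. By (1), the conjugacy class of $\epsilon$ meets the open set $\Omega$ in finitely many $U$-conjugacy classes, hence in a closed set.
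\end{proof}

We will apply (3) using the fact that, in a $p$-adic reductive group, the semisimple part of an element lies in the closure of its conjugacy class.

Put $\mc{P}=\Ig(k)$. Fix a compact open subgroup $K_0\subset\mc{G}$ that is small enough for (I1) and has torsion-free projection to $J(\Q_p)$. It acts freely on both $\mc{P}$ and $\mc{M}$.

\begin{definition}
A finite tuple $S$ of commuting elements of $\mc{G}$ is \emph{toral} if its component $S_p$ lies in a maximal torus of $J$, and the centralizer of $S_p$ in $G$ is contained in $J$. We denote this centralizer by $H_p(S)$. For $v\neq p,\infty$ we write $H_v(S)$ for the centralizer of $S_v$ in $G_{\Q_v}$. A toral tuple is \emph{regular} if $H_p(S)$ is a torus.
\end{definition}

By \eqref{eq:M}, the $\mc{G}_S$-orbits in $\mc{M}^S$ correspond to the isomorphism classes of pairs $(\beta,S_1)$, where $\beta$ is admissible, $S_1$ is a tuple in $G_\beta(\Q)$, and $i_\beta(S_1)$ is conjugate to $S$. The stabilizer of a point of the orbit is the centralizer of $S_1$ in $G_\beta(\Q)$.

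\begin{lemma}\label{lem:Mfinite}
Let $S$ be toral. For each such pair $(\beta,S_1)$, with $\beta=(\nu,x)$, the centralizer of $S_1$ in $G_{\ov{\Q}}$ centralizes $\nu$. The $\mc{G}_S$-set $\mc{M}^S$ has finite mass.
\end{lemma}
\begin{proof}
Since $S$ is toral, the centralizer of $S_1$ centralizes the component of $\nu$ at $v_p$. It is stable under the operators $\Int(x_w)\circ w$, so it centralizes the components at all places above $p$. The remaining components are central or trivial. The first assertion now follows from (B1).

Fix one pair, and let $H\subset G_\beta$ be the centralizer of $S_1$. Its orbit is $H(\Q)\backslash H(\A_f)$, which has finite mass by the finiteness of class numbers. By Lemma \ref{lem:twist}(1), any other pair is $(t\beta,S_1)$ for some $t\in\B(\Q,H)$ that is trivial at all finite places. At $\infty$, the cocycles $t\beta$ and $\beta$ have the same central Newton cocharacter. So $t\in H^1(\Q,H)$ by (B1). There are only finitely many such $t$ by \cite[Th\'eor\`eme 7.1]{BS}.
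\end{proof}

\begin{lemma}\label{lem:rational}
Let $S$ be a toral tuple with a fixed point in $\mc{P}$ or in $\mc{M}$. Then there is a tuple in $G(\ov{\Q})$ that is geometrically conjugate to $S_v$ for every finite $v$, including $p$. Moreover, $H_q(S)^\circ$ is split for infinitely many primes $q$.
\end{lemma}
\begin{proof}
For $\mc{M}$, take the tuple $S_1$ above. For $\mc{P}$, use Lemma \ref{lem:lift} to choose a lifting datum with $S_p\subset j(T)$, and let $S'=(S^p,j^{-1}(S_p))$, a tuple in $G(\A_f)$. By (I3) it fixes a point $[h,g]\in\Sh(C)$. Then $gS'g^{-1}$ lies in $G(\Q)$, and we take this tuple. In both cases the groups $H_q(S)^\circ$ for $q\neq p$ are the localizations of a single reductive $\Q$-group.
\end{proof}

\subsection{Fixed points: regular case}

\begin{proposition}\label{prop:regular}
If $S$ is regular, then $\mc{P}^S\cong\mc{M}^S$ as $\mc{G}_S$-sets.
\end{proposition}
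\begin{proof}
Choose a lifting datum $(T,\lambda,j)$ with $j(T)=H_p(S)$, and put $S'=(S^p,j^{-1}(S_p))$. Then $j$ identifies the centralizer of $S'$ in $G(\A_f)$ with $\mc{G}_S$. Let $Z$ be the set of fixed points of $S'$ in $\pi_\HT^{-1}(y_\lambda)$.

We begin by describing $Z$. A point $[h,g]$ is fixed by $S'$ exactly when $S_0=gS'g^{-1}$ lies in $G(\Q)$ and fixes $h$. The centralizer of $S_0$ is then a maximal torus $T_0$, and $h$ factors through it. So the point is special, and (I3) gives
\begin{equation}\label{eq:Z}
Z=\Ig(\mc{O}^\flat)^S.
\end{equation}
The cocharacter $\lambda_0=g_p\lambda g_p^{-1}\in X_*(T_0)$ depends only on $S_0$. By \eqref{eq:HTspecial}, the point lies over $y_\lambda$ exactly when $\mu_h=\lambda_0$, and this equation determines $h$. Hence the $\mc{G}_S$-orbits in $Z$ correspond to the $G(\Q)$-conjugacy classes of tuples $S_0$ in $G(\Q)$ such that
\begin{enumerate}
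\item[(i)] $S_0$ is $G(\A_f)$-conjugate to $S'$, and
\item[(ii)] $\lambda_0=\mu_h$ for some $h\in X$ factoring through $T_0$.
\end{enumerate}
The orbit attached to $S_0$ is $T_0(\Q)\backslash T_0(\A_f)$.

Conjugacy of an adelic tuple to $S_0$ can be tested one place at a time. Indeed, the orbit $G/T_0$ of $S_0$ is closed, because $S_0$ lies in a torus. At almost all $v$, an integral tuple conjugate to $S_0$ therefore gives a $\Z_v$-point of $G/T_0$, and this point lifts to $G(\Z_v)$ by Lang's theorem.

Next we compare $Z$ with $\mc{M}^S$. Send $S_0$ to the pair $(\theta_{\lambda_0},S_0)$. At $p$ we have
\begin{equation*}
(\theta_{\lambda_0},S_0)_p\cong(b_\lambda,j^{-1}(S_p))\cong(b,S_p).
\end{equation*}
So $\theta_{\lambda_0}$ is admissible, by (ii) and Key Example \ref{ex:special}. At $v\neq p,\infty$ the cocycle is trivial in $T_0$, so the pair is isomorphic to $(1,S_v)$. The pair thus defines an orbit in $\mc{M}^S$.

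Conversely, let $(\beta,S_1)$ define an orbit in $\mc{M}^S$. The centralizer $T_1$ of $S_1$ is a maximal torus of $G_\beta$. An isomorphism $(\beta,S_1)_p\cong(b_\lambda,j^{-1}(S_p))$ identifies $T_{1,\Q_p}$ with $T$, independently of its choice, and so carries $\lambda$ to some $\lambda_1\in X_*(T_1)$. For every finite $v$ we then have
\begin{equation*}
(\theta_{\lambda_1}^{-1}\beta,S_1)_v\cong(1,S'_v).
\end{equation*}
By Proposition \ref{prop:untwist}, the cocycle $\theta_{\lambda_1}^{-1}\beta$ is trivial. A trivialization carries $S_1$ to a tuple $S_0$ in $G(\Q)$, unique up to $G(\Q)$-conjugacy. It satisfies (i) by the last display and (ii) by the same proposition.

These two constructions are inverse to each other. They preserve the subgroup $T_0(\Q)\subset\mc{G}_S$, since the identification of $T_0(\A_f)$ with $\mc{G}_S$ is determined by the tuples. Hence $Z\cong\mc{M}^S$.

It remains to show that every $x\in\Ig(\mc{O}^\flat)^S$ is a $k$-point. By \eqref{eq:Z} and Lemma \ref{lem:Mfinite}, this set has finite mass. The element $z$ is central in $\mc{G}_S$, so for each small $K$ there is $m>0$ with $xz^m\in xK$. By (I2), the image of $x$ in $\Ig_K(\mc{O}^\flat)$ lies in the fixed scheme of a power of Frobenius, which is a finite set of $k$-points. So this image lies in $\Ig_K(k)$. As $K$ is arbitrary, $x\in\Ig(k)$.
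\end{proof}

\subsection{Fixed points: general case}

\begin{proposition}\label{prop:general}
Let $S$ be a toral tuple such that $\mc{P}^S$ has finite mass. Then $\mc{P}^S$ and $\mc{M}^S$ have the same mass.
\end{proposition}
\begin{proof}
Write $H_v=H_v(S)$. We use induction on the dimension of $H_p$, and then on its number of components. By Proposition \ref{prop:regular} we may assume that $H_p$ is not a torus. We may also assume that one of the two sets is non-empty. By Lemma \ref{lem:rational}, there is then a prime $q\neq p$ such that $H_q^\circ$ is split and $H_q$ is not a torus.

We choose a non-compact open subgroup $L\subset H_q^\circ(\Q_q)$ that meets the center of $H_q$ in a compact group $Z_L$. Let $L^1\subset H_q^\circ(\Q_q)$ be the subgroup on which all algebraic characters of $H_q^\circ$ have absolute value one. If $H_q^\circ$ is not a torus, take $L=L^1$. Otherwise $H_q^\circ$ is a maximal torus of $G$, and we take $L=\eta(q)^\Z L^1$ for a $G$-regular cocharacter $\eta$ of $H_q^\circ$. In the second case the elements of $L$ outside $L^1$ have centralizer $H_q^\circ\neq H_q$, so they are not central in $H_q$.

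Choose a compact open subgroup $U=U_qU^q$ of $\mc{G}_S\cap K_0$ with $U_q\subset L$ and with projection at $p$ contained in $H_p^\circ(\Q_p)$. Put
\begin{equation*}
d=|\mc{P}^S/U|-|\mc{M}^S/U|.
\end{equation*}
Both terms are finite, the second by Lemma \ref{lem:Mfinite}. We must show that $d=0$.

Let $\epsilon\in LU^q$ have a fixed point in $\mc{P}^S$ or in $\mc{M}^S$. By Lemma \ref{lem:fix}(2) and (3), applied to the group $\mc{G}_S$, the element $\epsilon_p\in H_p^\circ(\Q_p)$ is semisimple. It lies in a maximal torus of $H_p^\circ$. This torus is maximal in $J$ and contains $S_p$, because $S_p$ lies in the center of $H_p^\circ$. So the tuple $(S,\epsilon)$ is toral, and its fixed point set in $\mc{P}$ has finite mass.

Suppose that $H_p(S,\epsilon)=H_p$. Lemma \ref{lem:rational}, applied to $(S,\epsilon)$, shows that $\epsilon_q$ is central in $H_q$. So $\epsilon$ lies in the compact group $Z_LU^q$, and a positive power of $\epsilon$ lies in $U$. As $U$ acts freely, this power is trivial. Then $\epsilon_p=1$ by our choice of $K_0$, and $\epsilon=1$ by Lemma \ref{lem:rational} again. For every $\epsilon\neq1$ in $LU^q$, the inductive hypothesis therefore gives
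\begin{equation*}
|\mc{P}^{(S,\epsilon)}/U_\epsilon|=|\mc{M}^{(S,\epsilon)}/U_\epsilon|.
\end{equation*}

Let $\mc{H}$ be the Hecke algebra of compactly supported $U_q$-bi-invariant functions on $L$, with $\vol(U_q)=1$. It acts on the finite-dimensional spaces $\C[\mc{P}^S/U]$ and $\C[\mc{M}^S/U]$. We compute the trace of each double coset by Lemma \ref{lem:fix}. All terms with $\epsilon\neq1$ cancel, and we obtain
\begin{equation}\label{eq:plancherel}
\tr\big(\phi\mid\C[\mc{P}^S/U]\big)-\tr\big(\phi\mid\C[\mc{M}^S/U]\big)=d\,\phi(1)\qquad(\phi\in\mc{H}).
\end{equation}
The algebra $\mc{H}$ is infinite-dimensional because $L$ is not compact. So some non-zero $\psi\in\mc{H}$ acts by zero on both spaces. Take $\phi=\psi*\psi^*$, where $\psi^*(g)=\ov{\psi(g^{-1})}$. The left side of \eqref{eq:plancherel} vanishes, while $\phi(1)=\int_L|\psi|^2>0$. Hence $d=0$.
\end{proof}

\subsection{Proof of the trace formula}

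\begin{proof}[Proof of Theorem \ref{thm:main}]
By linearity we may take $f=\vol(K)^{-1}1_\Omega$, where $K\subset K_0$ is compact open and $\Omega$ is a double coset of $K$. We make two preliminary observations.

First, the eigenvalues of the elements of $\Omega_p$ in a faithful representation of $G$ have bounded valuations. So for large $n$ and $\delta\in\Omega_pz^n$, the eigenvalues of $\delta$ on distinct weight spaces of $\nu_b$ are distinct. The centralizer of $\delta$ in $G$ is then contained in $J$.

Second, $J$ has finitely many conjugacy classes of maximal tori, and in each torus the elements whose eigenvalues have bounded valuations form a compact set. So there is a compact $K$-bi-invariant set $\Omega'\supset\Omega$ that contains a conjugate of $(\gamma^p,\gamma_{p,\mathrm{ss}})$ for every $\gamma\in\Omega$.

We now use the theorem of Fujiwara and Varshavsky \cite{Fuj}, \cite[Theorem 2.3.2]{Var}. Consider a correspondence with finite projections on a separated scheme of finite type over a finite field. The theorem says that its twist by a sufficiently high power of Frobenius has finitely many fixed points, and that its trace on compactly supported cohomology is the sum of its traces on the stalks at these points. Perfection does not change the \'etale site, so by (I1) and (I2) this applies to the Hecke correspondences on $\Ig_K$. For large $n$ we find that $\Fix(\mc{P},\Omega'z^n)$ is finite, and by Lemma \ref{lem:fix}(1) that
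\begin{equation}\label{eq:lefschetz}
\tr\big(f^{(n)}\mid H_c(\Ig,\xi)\big)=\sum_\gamma|\mc{P}^\gamma/K_\gamma|\,\tr\xi(\gamma_\ell).
\end{equation}
Here $\gamma$ runs over the $K$-conjugacy classes in $\Omega z^n$.

If $\gamma\in\Omega z^n$ has a fixed point in $\mc{P}$, then $\gamma_p$ is semisimple, by Lemma \ref{lem:fix}(3) applied to $\Omega'z^n$. The same holds if $\gamma$ has a fixed point in $\mc{M}$, since the elements of $G_\beta(\Q)$ are semisimple. In either case $\gamma$ is toral by the first observation. Proposition \ref{prop:general} thus allows us to replace $\mc{P}$ by $\mc{M}$ in \eqref{eq:lefschetz}. The result is the sum of $\tr\xi(\gamma_\ell)$ over $\Fix(\mc{M},\Omega z^n)$, which equals
\begin{equation*}
\sum_\beta\int_{G_\beta(\Q)\backslash\mc{G}}\ \sum_{\epsilon\in G_\beta(\Q)}f^{(n)}(g^{-1}i_\beta(\epsilon)g)\tr\xi(\epsilon)\,dg.
\end{equation*}
Grouping the elements $\epsilon$ into conjugacy classes gives \eqref{eq:main1}.

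We pass from \eqref{eq:main1} to \eqref{eq:main2} in three steps. In both sums we need only consider terms whose conjugacy class meets $\Omega z^n$.

\emph{Step 1.} Let $(\beta,\epsilon)$ be such a term of \eqref{eq:main1}. Apply Proposition \ref{prop:untwist} to a maximal torus of $G_\beta$ containing $\epsilon$. We get $(\beta,\epsilon)\cong(\beta_0,\gamma_0)$, where $\gamma_0\in G(\Q)$ is elliptic over $\R$ and $\beta_0$ is a cocycle in $I_0=G_{\gamma_0}^\circ$. It is basic in $I_0$ by Lemma \ref{lem:Mfinite}. If $g$ is an isomorphism between two pairs of this form, then $g^{-1}\tau(g)\in I_0(\ov{\Q})$ for all $\tau\in\Gamma$. So the stable class of $\gamma_0$ is determined. Conversely, any $g$ realizing a stable conjugacy carries such a pair to another one. We may therefore take $\gamma_0$ to be the chosen representative of its stable class.

\emph{Step 2.} Fix $\gamma_0$. Two cocycles in $I_0$ give isomorphic pairs exactly when they are related by an element of $G_{\gamma_0}(\ov{\Q})$. The image of such an element in $G_{\gamma_0}/I_0$ is rational, and every rational component occurs. Hence the number of classes $\beta_0\in\B(\Q,I_0)$ giving the pair $(\beta,\epsilon)$ is
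\begin{equation*}
|(G_{\gamma_0}/I_0)(\Q)|\big/[G_{\beta,\epsilon}(\Q):G^\circ_{\beta,\epsilon}(\Q)].
\end{equation*}
The localizations of $\beta_0$ at the finite places form a Kottwitz parameter $\mf{c}$, and its localization at $\infty$ is $b_h$ by Lemma \ref{lem:real}(2). In particular $G_{\beta,\epsilon}^\circ=I_{\mf{c}}$. So \eqref{eq:main1} equals
\begin{equation*}
\sum_{\gamma_0}\frac{\tr\xi(\gamma_0)}{|(G_{\gamma_0}/I_0)(\Q)|}\sum_{\mf{c}}m(\mf{c})\vol\big(I_{\mf{c}}(\Q)\backslash I_{\mf{c}}(\A_f)\big)\,O_{\gamma_{\mf{c}}}(f^{(n)}),
\end{equation*}
where $m(\mf{c})$ is the number of basic classes in $\B(\Q,I_0)$ with parameter $\mf{c}$ and admissible image. Terms with $m(\mf{c})=0$ are omitted.

\emph{Step 3.} By (B2) and (B3), the classes counted by $m(\mf{c})$ correspond to the elements of $A(\pi_1(I_0))$ with localizations $\kappa_{I_0}(a_v)$, $\kappa_{I_0}(b_0)$ and $\mu_h$, and with image $\mu\otimes(v_\infty-v_p)$ in $A(\pi_1(G))$. Subtract $\mu_h\otimes(v_\infty-v_p)$. Then $m(\mf{c})$ is the number of elements of
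\begin{equation*}
\ker\big(A(\pi_1(I_0))\to A(\pi_1(G))\big)=\mathrm{im}\,A(N)
\end{equation*}
whose localization is the image of $n_v$ at each finite $v$ and is zero at $\infty$. By \eqref{eq:A} for the module $N$, such an element exists if and only if $\alpha(\mf{c})=0$.

When one exists, $m(\mf{c})$ is the number of elements of this kernel all of whose localizations vanish. By (B1)--(B3), these correspond to the classes in $\ker^1(\Q,I_0)$ that become trivial in $G$. So $m(\mf{c})$ is the numerator of $c(\gamma_0)$, and we obtain \eqref{eq:main2}.
\end{proof}

\begin{remark}
In \cite{MC,BMS} the sum is restricted to parameters whose component at $p$ is acceptable. For large $n$, every semisimple element of $\Omega_pz^n$ is acceptable, so the restriction does not change the sum. Thus \eqref{eq:main2} is the formula of \cite[Conjecture 1.2.1]{BMS} for a cuspidal center, and Theorems \ref{thm:abelian} and \ref{thm:main} together give Theorem \ref{thm:intro}.
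\end{remark}

\subsection{Stabilization}
The main theorem of \cite{BMS} is a group-theoretic identity for the sum \eqref{eq:main2}, valid whenever $G_{\Q_p}$ is quasi-split. For $f=f^pf_p$ and large $n$, it attaches to each elliptic endoscopic datum $\mf{e}$ of $G$ a test function $h^{\mf{e},(n)}$ on the endoscopic group, or on a $z$-extension of it. Away from $p$ and $\infty$ this function is a transfer of $f^p$. At $\infty$ it is a combination of pseudo-coefficients determined by $\xi$. At $p$ it is a sum of ascents of transfers of $f_p^{(n)}$ to endoscopic groups of $J$. By \cite[Theorem 1.2.2 and \S4]{BMS}, the sum \eqref{eq:main2} equals $\sum_{\mf{e}}\iota(\mf{e})\,\mathrm{ST}^{\mf{e}}_{\mathrm{ell}}(h^{\mf{e},(n)})$. Here $\mathrm{ST}^{\mf{e}}_{\mathrm{ell}}$ is the elliptic part of the stable trace formula and $\iota(\mf{e})$ is the usual constant. Combining this with Theorems \ref{thm:abelian} and \ref{thm:main} gives our last result.

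\begin{corollary}\label{cor:stable}
Let $(G,X)$ be a Shimura datum with cuspidal center such that $G_{\Q_p}$ is quasi-split. Suppose that $(G,X)$ is of abelian type, or more generally that an Igusa variety for $b$ exists in the sense of Definition \ref{def:igusa}. Then for every $f=f^pf_p\in C_c^\infty(\mc{G})$ and all large $n$,
\begin{equation*}
\tr\big(f^{(n)}\mid H_c(\Ig,\xi)\big)=\sum_{\mf{e}}\iota(\mf{e})\,\mathrm{ST}^{\mf{e}}_{\mathrm{ell}}\big(h^{\mf{e},(n)}\big).
\end{equation*}
\end{corollary}

\end{document}
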